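\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{fct}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{mainthm}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\avg}{avg}

\title[Measure equivalence of perfect Lie groups]{Aperiodic cross sections and measure equivalence of perfect Lie groups}
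\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the perfect Lie groups \(N\rtimes S\), where \(N\) is simply connected nilpotent and \(S\) is a semisimple group of automorphisms without compact factors, of any real rank. We prove that two such groups are measure equivalent only if they are isomorphic, and that such a group is measure equivalent to a countable group precisely when a compact extension of it has a lattice. This yields connected unimodular Lie groups which are not measure equivalent to any countable group, although they have property (T) and cut--and--project actions of finite intersection covolume. The main tool is a cocycle superrigidity theorem along the radical, which needs no rank, integrability or Zariski density assumption on the cocycle.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

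Avraham-Re'em, Bj\"orklund and Cullman~\cite{ABC1,ABC2} have studied how close to periodic a cross section can be when the acting group has no lattice. They measure this by the intersection covolume, which depends on the position of the return times inside the group. Here we ask the same question for the weakest notion of periodicity, the one which sees only the equivalence relation on the cross section. For a large class of Lie groups we show that this relation remembers the acting group, and that even the weakest notion of periodicity forces the existence of a lattice, up to a compact extension.

\subsection{Cross sections and periodicity}

Let \(G\) be a unimodular locally compact second countable (lcsc) group, and let \((X,\mu)\) be a free ergodic probability preserving \(G\)-space with a locally integrable cross section \(Y\). The orbits of \(G\) cut out a countable equivalence relation \(E_{G}^{Y}\) on \(Y\), which preserves the transverse measure. By~\cite[Theorem~1]{ABC1}, the intersection covolume \(I_{\mu}(Y)\) equals the intensity \(\iota_{\mu}(Y)\) exactly when \(Y\) is \emph{completely periodic}, meaning that the return times sets are cosets of a lattice \(\Gamma<G\). In that case \(E_{G}^{Y}\) is the orbit relation of a free action of \(\Gamma\).

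Let us call \(Y\) {\bf abstractly periodic} if \(E_{G}^{Y}\) is stably isomorphic to the orbit relation of a free probability preserving action of some countable group. No link between this group and \(G\) is required. The groups without lattices considered in~\cite{ABC1,ABC2} are amenable, so all of their cross sections are abstractly periodic~\cite{CFW}. Furman~\cite{Fur2} found actions of simple Lie groups whose cross sections are not abstractly periodic, but these groups have lattices, and hence have other actions whose cross sections are. This raises the question whether \emph{every} unimodular lcsc group has an abstractly periodic cross section.

By~\cite[Theorem~A]{KKR}, two unimodular lcsc groups are {\bf measure equivalent} if and only if they have free ergodic actions with stably isomorphic cross section relations. The question is thus whether every such group is measure equivalent to a countable group.

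\subsection{Perfect Lie groups}

A {\bf perfect pair} \((N,S)\) consists of a nontrivial simply connected nilpotent Lie group \(N\) and a connected semisimple Lie subgroup \(S<\Aut(N)\) without compact factors, which fixes no nonzero vector in \(N/[N,N]\). The Lie algebras of the groups \(N\rtimes S\) are exactly the nonzero perfect real Lie algebras with no compact quotient and no simple direct factor. Examples are the Poincar\'e group, the Jacobi groups, and \(V\rtimes\mathrm{SL}_{2}(\R)\) for a faithful irreducible representation \(V\). If \(\Delta<S\) is closed and Zariski dense, then \(N\rtimes\Delta\) is unimodular.

\begin{mainthm}\label{mthm:class}
Let \((N,S)\) and \((N',S')\) be perfect pairs, and let \(\Delta<S\) and \(\Delta'<S'\) be closed Zariski dense subgroups. If \(N\rtimes\Delta\) and \(N'\rtimes\Delta'\) are measure equivalent, then there is an isomorphism \(N'\to N\) carrying \(S'\) to \(S\). In particular, \(N\rtimes S\) and \(N'\rtimes S'\) are measure equivalent if and only if they are isomorphic.
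\end{mainthm}

Taken alone, \(N\) is measure equivalent to \(\mathbb{Z}\), and \(S\) may be measure equivalent to a free group. The rigidity comes from the way \(S\) acts on \(N\). It persists when the second group is an arbitrary countable group.

\begin{mainthm}\label{mthm:count}
Let \((N,S)\) be a perfect pair, \(\Delta<S\) a closed Zariski dense subgroup, and \(\Lambda\) a countable group measure equivalent to \(N\rtimes\Delta\). Then there are a normal subgroup \(\Lambda_{1}\lhd\Lambda\) and homomorphisms \(j:\Lambda_{1}\to N\) and \(\rho:\Lambda\to\Aut(N)\) such that:
\begin{enumerate}
\item The kernel of \(j\) is finite and its image is a lattice in \(N\).
\item \(j(\gamma\lambda\gamma^{-1})=\rho(\gamma)(j(\lambda))\) for all \(\gamma\in\Lambda\) and \(\lambda\in\Lambda_{1}\).
\item \(\rho\) embeds \(\Lambda/\Lambda_{1}\) as a discrete subgroup of \(\Out(N)\), whose Zariski closure \(L\) contains \(S\) as a cocompact normal subgroup. If \(\Delta\) has finite covolume in \(S\), this subgroup is a lattice in \(L\).
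\end{enumerate}
\end{mainthm}

\begin{cor}\label{cor:crit}
For a perfect pair \((N,S)\) and \(G=N\rtimes S\), the following are equivalent:
\begin{enumerate}
\item Some free ergodic probability preserving \(G\)-space has an abstractly periodic cross section.
\item \(G\) is measure equivalent to a countable group.
\item \(N\rtimes SK\) has a lattice, for some compact group \(K<\Aut(N)\) commuting with \(S\).
\end{enumerate}
\end{cor}

\subsection{Groups without lattices}

We can now answer the question above. To the best of our knowledge, the following are the first unimodular lcsc groups known not to be measure equivalent to a countable group.

\begin{mainthm}\label{mthm:ex}
There are connected unimodular Lie groups \(G_{m,\lambda}\), where \(m\geq1\) and \(\lambda\in\R\setminus\{0,1\}\), with the following properties:
\begin{enumerate}
\item They are pairwise not measure equivalent, and they have property (T) when \(m\geq2\).
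\item If \(\lambda\) is rational, then \(G_{m,\lambda}\) has a lattice.
\item If \(\lambda\) is irrational, then \(G_{m,\lambda}\) is not measure equivalent to any countable group. Thus no cross section of a free ergodic action of it is abstractly periodic.
\item If \(\lambda\) is an algebraic irrational, then \(G_{m,\lambda}\) has a free cut--and--project action with a cross section of finite intersection covolume.
\end{enumerate}
\end{mainthm}

By (3) and (4), a group can contain cut--and--project sets, the basic examples of approximate lattices~\cite{BH}, and still have no countable group in its measure equivalence class.

\subsection{Superrigidity along the radical}

A Borel map \(\kappa:N\times X\to H\) into an lcsc group is {\bf tight} if for every \(\epsilon>0\) there is a compact set \(C\subset H\) with \(\mu(\kappa(n,\cdot)\in C)\geq1-\epsilon\) for all \(n\). All the results above rest on the following theorem.

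\begin{mainthm}\label{mthm:coc}
Let \((N,S)\) be a perfect pair, \(\Delta<S\) a closed Zariski dense subgroup, and \((X,\mu)\) a probability preserving space for \(G=N\rtimes\Delta\). Let \(\alpha:G\times X\to H\) be a Borel cocycle into a real algebraic group \(H<\GL_{r}(\R)\). Then there is an a.e. unique measurable family of unipotent representations \(\rho_{x}:N\to H\) such that
\[(n,x)\longmapsto\alpha(n,x)\rho_{x}(n)^{-1}\quad\text{is tight on }N\times X.\]
It satisfies \(\rho_{g.x}(gng^{-1})=\alpha(g,x)\rho_{x}(n)\alpha(g,x)^{-1}\) for every \(g\in G\) and a.e. \(x\).
\end{mainthm}

Theorems~\ref{mthm:class} and~\ref{mthm:count} are counterparts of the results of Zimmer~\cite{Zim} and Furman~\cite{Fur1} for simple groups of higher rank. The closest predecessor of Theorem~\ref{mthm:coc} is due to Witte~\cite{Wit}. He treats connected groups whose Levi factor has only simple factors of higher rank, and assumes that the cocycle has a reductive algebraic hull on this factor. That assumption is known to hold for integrable cocycles (see~\cite{FM}), but the cocycle of a measure equivalence need not be integrable.

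Witte starts from superrigidity of the Levi factor. We cannot do so, since \(\Delta\) may be \(\mathrm{SL}_{2}(\R)\) or a free group. We instead rescale the cocycle along \(N\) and study the limit. Relative property (T) makes the limit continuous, contracting elements of \(\Delta\) make it polynomial, and a symmetry makes it zero. Comparing a cocycle with an independent copy of itself goes back to Moore and Schmidt~\cite{MS}. Passing from self-couplings to a representation of \(\Lambda\) follows the scheme of Furman~\cite{Fur1} and Bader--Furman--Sauer~\cite{BFS}.

We do not treat groups with simple direct factors, nor the questions of~\cite{ABC1} on the minimal value of \(I_{\mu}(Y)\). Theorem~\ref{mthm:ex} suggests the following:

\begin{que}
For transcendental \(\lambda\), is \(G_{m,\lambda}\) measure equivalent to some lcsc group which admits a cut--and--project action?
\end{que}

\section{General preliminaries}

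Probability spaces are standard, except for the ultraproducts of Section~\ref{sct:se}. Actions are written \(g.x\), and \(\mathrm{c}_{g}\) denotes conjugation by \(g\). Cocycles satisfy \(\alpha(gh,x)=\alpha(g,h.x)\alpha(h,x)\). By~\cite[Appendix~B]{Zim} we may assume that cocycle identities, and the equivariance of Borel maps, hold everywhere on an invariant conull set. A cocycle is continuous in measure as a function of \(g\). The letter \(W\) stands for a finite dimensional Euclidean space. Tightness is defined as above for any acting group, and it is preserved by pointwise products and inverses.

\begin{fct}\label{fct:poly}
Let \(P_{x}\) be a measurable family of polynomial maps on a simply connected nilpotent group \(N\). If \((n,x)\mapsto P_{x}(n)\) is tight, then \(P_{x}\) is constant for a.e. \(x\).
\end{fct}

Indeed, a nonconstant polynomial tends to infinity along the powers of some element of a fixed countable dense set. Next is a form of the Borel density theorem; see~\cite[\S3.2]{Zim} and~\cite{BDL}.

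\begin{fct}\label{fct:bd}
Let a real algebraic group act algebraically on a variety \(\mathcal{V}\). Its orbits in \(\Prob(\mathcal{V})\) are locally closed. The stabilizer of \(\nu\in\Prob(\mathcal{V})\) is algebraic, and the subgroup fixing the support of \(\nu\) pointwise is cocompact in it. In particular, if \(S\) is connected semisimple without compact factors and \(\Delta<S\) is Zariski dense, then every \(\Delta\)-invariant \(\nu\) is carried by the fixed points of \(S\).
\end{fct}

We need a centre for measures without moments. For \(\nu\in\Prob(W)\), consider the points \(w\) such that each closed half-space containing \(w\) has mass at least \(1/(\dim W+1)\). They form a compact convex set, which is nonempty by the centerpoint theorem. Let \(\cen(\nu)\) be its centroid, taken in its affine span. The map \(\cen\) is Borel and commutes with invertible affine maps.

\begin{lem}\label{lem:tight}
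Let an lcsc group \(L\) preserve \((X,\mu)\), and let \(\kappa:L\times X\to H\) be a tight cocycle into a unimodular lcsc group.
\begin{enumerate}
\item The action \(l.(g,x)=(g\kappa(l,x)^{-1},l.x)\) on \(H\times X\) has an invariant integrable function \(h>0\).
\item If \(H=W\rtimes\mathrm{O}(W)\), there is \(\phi:X\to W\) with \(\phi(l.x)=\kappa(l,x)\phi(x)\). In particular, a tight \(W\)-valued cocycle is a coboundary.
\end{enumerate}
\end{lem}

\begin{proof}
Take a positive continuous \(\xi\in L^{2}(H)\), viewed as a function on \(H\times X\). Its projection \(\bar{\xi}\) to the invariant vectors lies in the closed convex hull of its orbit. For every invariant set \(E\subset X\) of positive measure, tightness gives \(\inf_{l}\langle l.\xi,\xi\mathbf{1}_{E}\rangle>0\). Hence \(\bar{\xi}(\cdot,x)\neq0\) for a.e. \(x\). Put \(h(g,x)=\sum_{i}2^{-i}\bar{\xi}(g_{i}g,x)^{2}\), where \((g_{i})\) is dense in \(H\). For (2), normalize \(h(g,x)\,dg\), push it to \(W\) by \(g\mapsto g^{-1}(0)\), and take the centre.
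\end{proof}

The next lemma is a variant of an argument in~\cite{MS}.

\begin{lem}\label{lem:lift}
Let \(W\) be a closed normal vector subgroup of a Lie group \(E\), on which \(E\) acts orthogonally. Assume that \(L\) is countable and amenable, or that \(L\) and \(E\) are simply connected nilpotent and \(W\) is central. Let \(\alpha:L\times X\to E\) be a cocycle over a probability preserving action, whose image in \(E/W\) does not depend on \(x\). If \(\alpha(l,x)\alpha(l,x')^{-1}\) is tight over \(X\times X\), then there are a continuous homomorphism \(\chi:L\to E\) and a map \(\phi:X\to W\) with \(\alpha(l,x)=\phi(l.x)\chi(l)\phi(x)^{-1}\).
\end{lem}

\begin{proof}
The law of \(\alpha(l,\cdot)\) lives on a coset of \(W\); let \(m(l)\) be its centre. For each \(\epsilon>0\) this law gives mass \(1-\epsilon\) to a ball whose radius does not depend on \(l\). For small \(\epsilon\) the ball contains the centre, so \(\alpha(l,x)m(l)^{-1}\) is tight. The cocycle identity then shows that \(m(l)m(l')m(ll')^{-1}\) is bounded in \(W\). As \(L\) is amenable as an abstract group, this bounded \(2\)-cocycle is the coboundary of a bounded function. So there is a homomorphism \(\chi\) with \(\chi(l)m(l)^{-1}\) bounded in \(W\). In the nilpotent case
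\begin{equation}\label{eq:chi}
\log\chi(l)=\lim\nolimits_{k\to\infty}k^{-1}\log m(l^{k}),
\end{equation}
so \(\chi\) is Borel, hence continuous. Now apply Lemma~\ref{lem:tight}(2) to the affine cocycle with translation part \(\alpha(l,x)\chi(l)^{-1}\) and linear part \(\mathrm{c}_{\chi(l)}\).
\end{proof}

\section{Strong ergodicity of all orders}\label{sct:se}

In this section and the next, \(S\) is a connected linear semisimple group without compact factors, acting by automorphisms on a simply connected nilpotent group \(N\). Moreover, \(\Delta\) is a \emph{countable} group with a homomorphism to \(S\) whose image is Zariski dense.

\subsection{Relative property (T)}

The following is a form of relative property (T). The abelian case is classical~\cite{Bur}, and the inductive step follows Chatterji, Witte Morris and Shah~\cite{CMS}.

\begin{lem}\label{lem:relT}
Assume that \(S\) fixes no nonzero vector in \(N/[N,N]\). Let \(\xi_{k}\) be unit vectors in unitary representations of \(N\rtimes\Delta\), with \(\|s.\xi_{k}-\xi_{k}\|\to0\) for every \(s\in\Delta\). Then the distance from \(\xi_{k}\) to the \(N\)-invariant vectors tends to \(0\).
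\end{lem}

\begin{proof}
It suffices to reach a contradiction when the representations have no \(N\)-invariant vectors. If \(N\) is abelian, the spectral measures of the \(\xi_{k}\) on \(\widehat{N}\setminus\{0\}\) are asymptotically invariant in total variation. A limit of their images in projective space is \(\Delta\)-invariant, contradicting Fact~\ref{fct:bd}.

Otherwise let \(Z\) be the last nontrivial term of the lower central series, and decompose the representation as \(\int^{\oplus}\mathcal{H}_{\chi}\) over \(\widehat{Z}\). Then \((N/Z)\rtimes\Delta\) acts on \(\int^{\oplus}\mathcal{H}_{\chi}\otimes\overline{\mathcal{H}}_{\chi}\). The map \(v\mapsto v\otimes\bar{v}/\|v\|\) is Lipschitz and positively homogeneous, so applied fibrewise it turns the \(\xi_{k}\) into asymptotically invariant unit vectors. By induction these are close to \(N\)-invariant vectors. A nonzero invariant vector in \(\mathcal{H}_{\chi}\otimes\overline{\mathcal{H}}_{\chi}\) yields a finite dimensional subrepresentation of \(\mathcal{H}_{\chi}\), on which \([N,N]\supset Z\) acts trivially. So \(\xi_{k}\) is close to the \(Z\)-invariant vectors, and a second use of the induction hypothesis gives the contradiction.
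\end{proof}

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter on \(\mathbb{N}\). We write \({}^{*}W\) for the ultrapower of \(W\), and \(\st\) for the standard part of a finite element. For a probability space \(X\), let \((\widehat{X},\hat{\mu})\) be its ultrapower with the Loeb measure. A function on \(\widehat{X}\) is {\bf internal} if it is given by a sequence of Borel functions. Every measurable real function on \(\widehat{X}\) is a.e. the standard part of an internal one. We use freely Keisler's Fubini theorem~\cite{Kei}, for products and for disintegrations. Note that \(c:L\times X\to W\) is tight if and only if \(c(l,\cdot)\) is a.e. finite for every \(l\in{}^{*}L\).

Let \(X\to Y\) be a factor map of probability preserving \(\Delta\)-spaces, with fibre measures \(\mu_{y}\) and fibre powers \(X_{Y}^{m}\). From now on \(Y\) denotes such a factor rather than a cross section, and \(y\) is the image of \(x\). We call the extension {\bf strongly ergodic of all orders} if, for every \(m\), each \(\Delta\)-invariant measurable function on \(\widehat{X_{Y}^{m}}\) is a.e. a function of \(y\). This property passes to \(X_{Y}^{2}\to Y\) and to intermediate factors.

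\begin{cor}\label{cor:se}
Under the assumption of Lemma~\ref{lem:relT}, let \(X\) be a probability preserving \(N\rtimes\Delta\)-space and \(Y\) its space of \(N\)-ergodic components. Then \(X\to Y\) is strongly ergodic of all orders.
\end{cor}

\begin{proof}
The group \(N^{m}\rtimes\Delta\) acts on \(X_{Y}^{m}\), and the \(N^{m}\)-invariant functions are the functions of \(y\). Apply Lemma~\ref{lem:relT} to \(N^{m}\).
\end{proof}

\begin{defn}
An {\bf odd system} is a factor map \(X\to Y\) of probability preserving \(N\rtimes\Delta\)-spaces which is strongly ergodic of all orders, with \(N\) acting trivially on \(Y\), together with a measure preserving involution \(\iota\) of \(X\) that commutes with the action and preserves the fibres. A function \(f\) is {\bf odd} if \(f\circ\iota=-f\).
\end{defn}

\begin{lem}\label{lem:sec}
Consider an odd system, and measurable maps \(\beta_{s}:\widehat{Y}\to\GL(W)\), \(s\in\Delta\).
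\begin{enumerate}
\item If \(f:\widehat{X}\to W\) is measurable and odd, and \(f(s.x)=\beta_{s}(y)f(x)\) for all \(s\), then \(f=0\) a.e.
\item Let instead the \(\beta_{s}\) be internal, with \(\beta_{s}^{\pm1}\) a.e. finite. If \(f:\widehat{X}\to{}^{*}W\) is internal and odd, and \(f(s.x)-\beta_{s}(y)f(x)\) is a.e. finite for all \(s\), then \(f\) is a.e. finite.
\end{enumerate}
\end{lem}

\begin{proof}
Put \(m=\dim W+2\), and let \(\R_{0}^{m}\) be the space of vectors with sum zero. For \((x_{1},\dotsc,x_{m})\in\widehat{X_{Y}^{m}}\) consider the linear map \(\lambda\mapsto\sum_{i}\lambda_{i}f(x_{i})\) on \(\R_{0}^{m}\).

In case (1) let \(\mathcal{R}\subset\R_{0}^{m}\) be its kernel. In case (2) let \(\mathcal{R}\) consist of the standard parts of the finite \(\lambda\in{}^{*}\R_{0}^{m}\) with finite image. This is the standard part of the span of the singular vectors with finite singular value. In both cases \(\mathcal{R}\) is a nonzero subspace which depends measurably on the tuple and is unchanged under \(\Delta\). It is thus a function of \(y\), and hence invariant under permutations of the coordinates. Since \(\R_{0}^{m}\) is irreducible under permutations, \(\mathcal{R}=\R_{0}^{m}\).

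So \(f(x)-f(x')\) is a.e. zero, respectively finite. The same then holds for \(f(\iota x)-f(x')\), and hence for \(2f(x)\).
\end{proof}

\section{Covariant cocycles}

Fix an odd system. A cocycle \(c:N\times X\to W\) is {\bf covariant} if for each \(s\in\Delta\) there are Borel maps \(\beta_{s}:Y\to\GL(W)\) and \(b_{s}:X\to W\) such that
\begin{equation}\label{eq:cov}
c(s(n),s.x)=\beta_{s}(y)c(n,x)+b_{s}(n.x)-b_{s}(x)\quad\text{for every }n\text{ and a.e. }x.
\end{equation}
Nothing is assumed about the size of \(\beta_{s}\) or \(b_{s}\). The aim of this section is:

\begin{prop}\label{prop:core}
Every odd covariant cocycle is a coboundary.
\end{prop}

Let \(V\) be a minimal nonzero \(S\)-invariant subspace of the centre of \(N\), and put \(d=\dim V\). The main task is to show that \(c\) is tight on \(V\). Until Section~\ref{sct:final} we assume that \(S\) acts nontrivially on \(V\).

\subsection{Contracting elements}

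\begin{lem}\label{lem:contr}
There are \(a_{i}\in\Delta\) and \(u_{i},w_{i}\in V\), \(1\leq i\leq2d\), such that \(a_{i}^{n}u_{i}\to0\) and \(a_{i}^{-n}w_{i}\to0\) as \(n\to+\infty\), and such that any \(d\) of the \(u_{i}\), and any \(d\) of the \(w_{i}\), form a basis.
\end{lem}

\begin{proof}
The image of \(\Delta\) in \(\GL(V)\) is irreducible and unbounded. The trace form of the simple algebra it spans is nondegenerate, so its traces are unbounded. Hence some \(a\in\Delta\) has an eigenvalue off the unit circle. As \(\det a=1\), there are nonzero \(u,w\) with \(a^{n}u\to0\) and \(a^{-n}w\to0\). By irreducibility, the basis conditions on \(u_{i}=g_{i}u\) and \(w_{i}=g_{i}w\) define a nonempty Zariski open set of tuples \((g_{i})\in S^{2d}\). Choose such a tuple from \(\Delta\), and put \(a_{i}=g_{i}ag_{i}^{-1}\).
\end{proof}

\subsection{The rescaled cocycle}

Fix a positive \(R\in{}^{*}\R\). Let \(V_{\mathrm{fin}}\) be the set of finite elements of \({}^{*}V\), with the Loeb measure \(\hat{m}\) of Lebesgue measure, and let \(B\) be the unit ball. For \(v\in V_{\mathrm{fin}}\) and \(x\in\widehat{X}\) we write \(v.x\) for the action of \(Rv\), and \(C(v,x)=c(Rv,x)\). Then
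\begin{equation}\label{eq:C}
C(v+v',x)=C(v',v.x)+C(v,x),\qquad C(sv,s.x)-\beta_{s}(y)C(v,x)\text{ is a.e. finite}.
\end{equation}
If \(p\geq0\) is a symmetric subadditive measurable function on \(V_{\mathrm{fin}}\), then averaging \(p(v)\leq p(v')+p(v-v')\) over \(|v'|\leq\eta/2\) gives
\begin{equation}\label{eq:avg}
\sup\nolimits_{|v|\leq\eta/2}p(v)\leq2^{d+1}\avg_{\eta B}p.
\end{equation}

Put \(\epsilon_{0}=2^{-d-1}/10\). Define the internal function \(t(y)\) as the least \(t\geq1\) such that \(|C(v,x)|>t\) has probability at most \(\epsilon_{0}\), when \(v\) is uniform in \(B\) and \(x\) has law \(\mu_{y}\). Let
\[p_{y}(v)\coloneqq\hat{\mu}_{y}\big(C(v,\cdot)/t(y)\text{ is infinite}\big).\]
This function is symmetric and subadditive, and by \eqref{eq:avg} it is at most \(1/10\) on \(B/2\).

\begin{claim}\label{clm:cont}
For a.e. \(y\) we have \(\sup_{|v|\leq\eta}p_{y}(v)\to0\) as the standard number \(\eta\) tends to \(0\).
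\end{claim}

\begin{proof}
Let \(\tau\geq1\) be an internal function on \(\widehat{Y}\). Given \(x\), declare \(v\sim v'\) if \((C(v,x)-C(v',x))/\tau(y)\) is finite. The classes are measurable, and only countably many of them are not null. For a class \(E\), write \(\st_{\ast}(\hat{m}|_{E})=\delta_{E}(v)\,dv\).

By Lebesgue's differentiation theorem, for a.e. \(v\) the proportion of the class \(E\) of \(v\) in \(v+\eta sB\) tends to \(\delta_{E}(\st v)\) as \(\eta\to0\), for every \(s\in\Delta\). The class of \(v\) at \(x\) is the translate by \(v\) of the class of \(0\) at \(v.x\). Since \(x\mapsto v.x\) preserves the measure, Fubini's theorem shows that for a.e. \(x\) the class of \(0\) has a density \(\delta_{\tau}(x)\) at \(0\), which is the same along all the ellipsoids \(sB\). By \eqref{eq:C},
\[\delta_{\tau}(s.x)=\delta_{\tau\circ s}(x).\]

Hence \(\delta\coloneqq\inf_{s}\delta_{t\circ s}\) is \(\Delta\)-invariant, so it is a function of \(y\). On the fibre over \(y\) the functions \(\delta_{t\circ s}\) are totally ordered, according to the size of \(t(s.y)\). Each of them has integral
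\[\int\delta_{t}\,d\hat{\mu}_{s.y}=1-\lim\nolimits_{\eta\to0}\avg_{\eta B}p_{s.y}\geq9/10.\]
Therefore \(\delta\geq9/10\), and so \(\delta_{t}\geq9/10\) a.e.

Now take \(\tau=t\). For a.e. \(x\), almost every \(v\) lies in a class of density at least \(9/10\) at \(\st v\). Thus the functions \(\delta_{E}\) sum to \(1\) and take values in \(\{0\}\cup[9/10,1]\), so they take only the values \(0\) and \(1\). It follows that \(\delta_{t}=1\) a.e., that is, \(\avg_{\eta B}p_{y}\to0\). Apply \eqref{eq:avg}.
\end{proof}

\begin{claim}\label{clm:fin}
For a.e. \(y\) we have \(p_{y}\equiv0\), and \(t(s.y)/t(y)\) is finite for all \(s\in\Delta\).
\end{claim}

\begin{proof}
By Claim~\ref{clm:cont}, \(p_{y}\) vanishes on infinitesimals, and \(V_{y}\coloneqq\{v\in V:p_{y}(v)=0\}\) is a closed subgroup. Let \(a=a_{i}\), \(u\in\Q u_{i}\) and \(w\in\Q w_{i}\). By \eqref{eq:C}, whenever \(t(a^{n}.y)\leq t(y)\) we have \(p_{y}(v)\leq p_{a^{n}.y}(a^{n}v)\).

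Given \(k,\ell\in\mathbb{N}\), consider the set where \(t(y)<t(a^{q\ell}.y)\) for all \(0<|q|\leq k\). It has \(k+1\) disjoint translates, so its measure is at most \(1/(k+1)\). Off this set,
\[\min\{p_{y}(u),p_{y}(w)\}\leq\sum\nolimits_{q=1}^{k}\big(p_{a^{q\ell}.y}(a^{q\ell}u)+p_{a^{-q\ell}.y}(a^{-q\ell}w)\big).\]
By Claim~\ref{clm:cont}, the integral of the right side tends to \(0\) as \(\ell\to\infty\). Since \(k\) is arbitrary, the minimum vanishes a.e.

So for each \(i\), the group \(V_{y}\) contains \(\R u_{i}\) or \(\R w_{i}\). One of the two options occurs \(d\) times, hence \(V_{y}=V\) and \(p_{y}\equiv0\). Finally, \eqref{eq:C} now shows that \(C(v,s.x)/t(y)\) is a.e. finite, which bounds \(t(s.y)\) by a finite multiple of \(t(y)\).
\end{proof}

\subsection{Vanishing of the blow-up}

By Claim~\ref{clm:fin}, the set \(Y_{\infty}\subset\widehat{Y}\) where \(t\) is infinite is \(\Delta\)-invariant. Put \(f(v,x)\coloneqq\st(C(v,x)/t(y))\) if \(y\in Y_{\infty}\), and \(f(v,x)\coloneqq0\) otherwise. Then \(f\) is odd in \(x\), and the finite errors in \eqref{eq:C} disappear:
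\begin{equation}\label{eq:f}
f(v+v',x)=f(v',v.x)+f(v,x),\qquad f(sv,s.x)=\tilde{\beta}_{s}(y)f(v,x),
\end{equation}
where \(\tilde{\beta}_{s}(y)=\st(\beta_{s}(y)t(y)/t(s.y))\in\GL(W)\).

\begin{claim}\label{clm:fcont}
\(f(v,\cdot)\to0\) in measure as \(\st v\to0\). In particular \(f(v,\cdot)=0\) for infinitesimal \(v\).
\end{claim}

\begin{proof}
For a.e. \(x\), disintegrate the image of \(\hat{m}\) under \(v\mapsto(\st v,f(v,x))\) as \(dv\,\pi_{x,v}\), with \(\pi_{x,v}\in\Prob(W)\). Use Lebesgue differentiation and Fubini's theorem as in Claim~\ref{clm:cont}. For a.e. \(x\), the law of \(f(v,x)\) for \(v\) uniform in \(\eta sB\) converges weakly, as \(\eta\to0\), to some \(\pi_{x}\in\Prob(W)\) independent of \(s\). Moreover,
\begin{equation}\label{eq:young}
\pi_{x,\st v}=f(v,x)+\pi_{v.x}\quad\text{for a.e. }(v,x).
\end{equation}
By \eqref{eq:f}, \(\pi_{s.x}=\tilde{\beta}_{s}(y)_{\ast}\pi_{x}\). So the odd function \(\cen(\pi_{x})\) vanishes by Lemma~\ref{lem:sec}(1). Taking centres in \eqref{eq:young} gives \(f(v,x)=\cen(\pi_{x,\st v})\), which depends only on \(x\) and \(\st v\). Hence \(\pi_{x,\st v}\) is the Dirac mass at \(f(v,x)\), and \(\pi_{x}\) is the Dirac mass at \(0\). Apply \eqref{eq:avg} to \(p(v)=\int\min\{|f(v,x)|,1\}\,d\hat{\mu}\).
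\end{proof}

\begin{claim}\label{clm:mixed}
If \(u\in\R u_{i}\) and \(w\in\R w_{i}\), then \(f(u+w,x)=f(u,x)+f(w,x)\) for a.e. \(x\).
\end{claim}

\begin{proof}
Put \(a=a_{i}\) and \(g_{n}(x)\coloneqq f(a^{n}u+a^{n}w,x)-f(a^{n}u,x)-f(a^{n}w,x)\). By \eqref{eq:f},
\[g_{n}(x)=f(a^{n}u,(a^{n}w).x)-f(a^{n}u,x)=f(a^{n}w,(a^{n}u).x)-f(a^{n}w,x).\]
So \(g_{n}\to0\) in measure both as \(n\to+\infty\) and as \(n\to-\infty\). Also \(g_{n+q}(a^{q}.x)=\tilde{\beta}_{a^{q}}(y)g_{n}(x)\).

Fix \(k,\ell\in\mathbb{N}\). Let \(A_{q}\) be the event that \(g_{q\ell}(x)\) is a linear combination of the vectors \(g_{q'\ell}(x)\), \(0<|q'-q|\leq k\), with coefficients in \([-1,1]\). By the last identity, all the \(A_{q}\) have the same measure. Among \(g_{\ell}(x),\dotsc,g_{k\ell}(x)\), choose a basis of their span of maximal volume. By Cramer's rule the other vectors have coordinates in \([-1,1]\) in this basis. So at least \(k-\dim W\) of the events \(A_{1},\dotsc,A_{k}\) hold at \(x\), and \(\hat{\mu}(A_{0})\geq1-(\dim W)/k\).

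On \(A_{0}\) we have \(|g_{0}|\leq\sum_{0<|q|\leq k}|g_{q\ell}|\). Letting \(\ell\to\infty\) and then \(k\to\infty\) gives \(g_{0}=0\).
\end{proof}

\begin{claim}\label{clm:null}
The set \(Y_{\infty}\) is null.
\end{claim}

\begin{proof}
View \(f\) as a continuous map \(V\to L^{0}(\widehat{X},W)\), and let \(D_{v}\) be the difference operator in the direction \(v\). By Claim~\ref{clm:mixed} and \eqref{eq:f}, \(D_{u}D_{w}f=0\) whenever \(u\in\R u_{i}\) and \(w\in\R w_{i}\) for the same \(i\).

For each \(J\subset\{1,\dotsc,2d\}\) of size \(d\), every \(D_{v}\) lies in the ideal of the group ring \(\R[V]\) generated by the \(D_{ru_{i}}\) with \(i\in J\) and \(r\in\R\). The same holds for the \(w_{i}\). Expand a product of \(M=2\binom{2d}{d}\) differences, using each of these \(M\) ideals for one factor. In every term, the indices \(i\) occurring with \(u_{i}\) meet every \(J\), so there are at least \(d+1\) of them, and likewise for the \(w_{i}\). Some index thus occurs with both, and the term kills \(f\).

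So all \(M\)-th differences of \(f\) vanish. By interpolation on rational points and continuity, \(f(v,x)=P_{x}(v)\) for a measurable family of polynomials \(P_{x}:V\to W\) of degree less than \(M\). This family is odd, and \(P_{s.x}=\tilde{\beta}_{s}(y)P_{x}\circ s^{-1}\). Lemma~\ref{lem:sec}(1), applied in the space of such polynomials, gives \(P_{x}=0\).

Together with Claim~\ref{clm:fcont}, this gives \(f(v,\cdot)=0\) for every \(v\in V_{\mathrm{fin}}\). But for \(y\in Y_{\infty}\), the minimality of \(t(y)\) means that \(|C(v,x)|>t(y)/2\) with probability greater than \(\epsilon_{0}\). So \(Y_{\infty}\) is null.
\end{proof}

\subsection{Final proof of Proposition~\ref{prop:core}}\label{sct:final}

\begin{proof}
If \(S\) acts nontrivially on \(V\), Claims~\ref{clm:fin} and~\ref{clm:null} show that \(c(Rv,\cdot)\) is a.e. finite for every \(R\) and every finite \(v\). If \(S\) acts trivially on \(V\), then for \(z\in{}^{*}V\) the function \(c(z,\cdot)\) satisfies the hypothesis of Lemma~\ref{lem:sec}(2), by \eqref{eq:cov}, so it is a.e. finite. In both cases \(c\) is tight on \(V\).

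By Lemma~\ref{lem:tight}(2), \(c\) is a coboundary on \(V\), and we may take the transfer function to be odd. Subtracting its coboundary on all of \(N\) keeps \(c\) odd and covariant, so assume that \(c\) vanishes on \(V\). As \(V\) is central, each \(c(n,\cdot)\) is then \(V\)-invariant, and so is each \(b_{s}\) by \eqref{eq:cov}. Therefore \(c\) descends to an odd covariant cocycle of \(N/V\) over the space of \(V\)-ergodic components of \(X\). This is again an odd system over \(Y\), and we conclude by induction on \(\dim N\).
\end{proof}

\section{Superrigidity along the radical}

\begin{proof}[Proof of Theorem~\ref{mthm:coc}]
If \(\rho_{x}\) and \(\rho_{x}'\) are two solutions, then \(\rho_{x}(n)\rho_{x}'(n)^{-1}\) is tight and polynomial in \(n\), so \(\rho_{x}=\rho_{x}'\) by Fact~\ref{fct:poly}. Since
\[\alpha(gng^{-1},g.x)=\alpha(g,n.x)\alpha(n,x)\alpha(g,x)^{-1},\]
the family \(n\mapsto\alpha(g,x)^{-1}\rho_{g.x}(gng^{-1})\alpha(g,x)\) is again a solution. This proves the equivariance.

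For existence we make some reductions. We may replace \(\alpha\) by a cohomologous cocycle, conjugating \(\rho_{x}\) accordingly. We may pass to an extension of \(X\), because uniqueness on the fibre square shows that a solution descends. We may replace \(\Delta\) by a countable dense subgroup with the discrete topology. Finally we may assume ergodicity, since the unique solutions on the ergodic components fit together by measurable selection (cf.~\cite{FMW}). After a finite extension, we can thus assume that \(H\) is the algebraic hull of \(\alpha\) and is Zariski connected~\cite[\S9.2]{Zim}. Write \(H=L\ltimes U\), with \(L\) reductive and \(U\) unipotent.

\smallskip
\emph{Step 1: the reductive part.} Let \(\bar{L}\) be a noncompact adjoint simple quotient of \(L\), and \(P\) a minimal parabolic subgroup of \(\bar{L}\). As \(N\) is amenable, there is a map \(\nu:X\to\Prob(\bar{L}/P)\) with \(\nu_{n.x}=\alpha(n,x)\nu_{x}\). The maps \(\nu_{x}^{s}\coloneqq\alpha(s,x)^{-1}\nu_{s.x}\), \(s\in\Delta\), have the same property. Their common stabilizer \(M_{x}<\bar{L}\) is algebraic and amenable~\cite[\S3.2]{Zim}, and \(M_{g.x}=\alpha(g,x)M_{x}\alpha(g,x)^{-1}\) for all \(g\in G\).

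Apply the cocycle reduction lemma~\cite[Lemma~5.2.11]{Zim} to the Lie algebra of \(M_{x}\). As \(H\) is the hull, this Lie algebra is an ideal, and so it is zero. Applying the lemma next to the uniform measure on the finite group \(M_{x}\), we find that \(M_{x}\) is normal, hence trivial. So for a.e. \(x\), finitely many of the \(\nu_{x}^{s}\) have trivial common stabilizer, and the finite set can be chosen \(N\)-invariantly. By Fact~\ref{fct:bd}, the image of \(L\) in the product of all the groups \(\bar{L}\) acts freely and smoothly on the resulting tuples of measures. After a cohomology, the image of \(\alpha\) in every \(\bar{L}\) is therefore trivial on \(N\).

Next let \(\omega=\log|\chi\circ\alpha|\) for a real algebraic character \(\chi\) of \(H\). Apply Lemma~\ref{lem:relT} to the constant function, in the Koopman representations twisted by \(e^{i\epsilon\omega}\). It gives \(\sup_{n\in N}\|e^{i\epsilon\omega(n,\cdot)}-1\|_{2}\to0\) as \(\epsilon\to0\). So \(\omega\) is tight on \(N\), and is a coboundary there. After a cohomology with values in the split centre of \(L\), we get \(\alpha(n,x)\in KU\). Here \(K\lhd L\) is the common kernel of the maps \(L\to\bar{L}\) and \(\log|\chi|\), which is compact.

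\smallskip
\emph{Step 2: the compact part.} Let \(\bar{\alpha}\) be the \(L\)-component of \(\alpha\). Modulo \(K\), each \(\bar{\alpha}(s,\cdot)\) is \(N\)-invariant. So \(\bar{\alpha}(s,x)\in Kl_{s}(x)\) for an \(N\)-invariant map \(l_{s}:X\to L\). On \(X\times K\), with Haar measure on \(K\), put
\[n.(x,k)=(n.x,\bar{\alpha}(n,x)k),\qquad s.(x,k)=(s.x,\bar{\alpha}(s,x)k\,l_{s}(x)^{-1}).\]
These maps preserve the measure and satisfy \(s\circ n=s(n)\circ s\). They define an action of \(N\rtimes\widetilde{\Delta}\), where \(\widetilde{\Delta}\) is the free group on the set \(\Delta\). The lift of \(\alpha\), conjugated by the coordinate \(k\), takes values in \(U\) on \(N\). We rename \(\widetilde{\Delta}\) as \(\Delta\) and assume that \(\alpha(n,x)\in U\). Ergodicity is not needed any more.

\smallskip
\emph{Step 3: the unipotent part.} Let \(Y\) be the space of \(N\)-ergodic components, and \((U_{q})\) the lower central series of \(U\). Suppose that \(\alpha(n,x)=\rho_{y}(n)\) modulo \(U_{q}\), for homomorphisms \(\rho_{y}:N\to U/U_{q}\). We work modulo \(U_{q+1}\), and put \(W=U_{q}/U_{q+1}\).

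In \(H/U_{q}\) we have \(\alpha(s,n.x)=\rho_{s.y}(s(n))\alpha(s,x)\rho_{y}(n)^{-1}\). The left side is tight in \(n\) and the right side is polynomial, so both are constant. Hence \(\alpha(s,x)=b_{s}(x)h_{s}(y)\) with \(b_{s}(x)\in W\).

By Corollary~\ref{cor:se}, \(X_{Y}^{2}\to Y\) with the flip is an odd system. As \(W\) is central in \(U/U_{q+1}\),
\[c(n,(x,x'))\coloneqq\alpha(n,x)\alpha(n,x')^{-1}\in W\]
is an odd cocycle. It satisfies \eqref{eq:cov} with the matrices \(\Ad h_{s}(y)\) and the functions \(b_{s}(x)-b_{s}(x')\). By Proposition~\ref{prop:core} it is a coboundary, so it is tight on a.e. fibre.

Lemma~\ref{lem:lift} gives homomorphisms \(\chi_{y}:N\to U/U_{q+1}\), which are measurable in \(y\) by \eqref{eq:chi}. The \(W\)-valued cocycle \(\alpha(n,x)\chi_{y}(n)^{-1}\) is tight on a.e. fibre, hence tight, hence a coboundary. This replaces \(q\) by \(q+1\). After finitely many steps \(\alpha(n,x)=\rho_{y}(n)\), as required.
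\end{proof}

\section{Couplings and the classification}

A {\bf coupling} of unimodular lcsc groups \(G\) and \(G'\) is a measure preserving \(G\times G'\)-space \(\Omega\) which, as a \(G\)-space, is isomorphic to \(G\times X\) for a space \(X\) of finite positive measure, and likewise for \(G'\). Two groups are measure equivalent if they have a coupling~\cite{BFS,KKR}. Let \(G=N\rtimes\Delta\) and \(G'=N'\rtimes\Delta'\) be as in Theorem~\ref{mthm:class}.

\begin{prop}\label{prop:slope}
For every coupling \(\Omega\) of \(G\) and \(G'\) there is a measurable family of isomorphisms \(A_{\omega}:N'\to N\) such that:
\begin{enumerate}
\item \(A_{(g,g').\omega}=\mathrm{c}_{g}\circ A_{\omega}\circ\mathrm{c}_{g'}^{-1}\).
\item The {\bf twisted action} \(n'\ast\omega\coloneqq(A_{\omega}(n'),n').\omega\) of \(N'\) preserves an equivalent probability measure.
\item There is \(\psi:\Omega\to N\) with \(\psi((n,n').\omega)=nA_{\omega}(n')^{-1}\psi(\omega)\).
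\end{enumerate}
\end{prop}

\begin{proof}
Write \(\Omega=G\times X\) and \(g'.(g,x)=(g\alpha(g',x)^{-1},g'.x)\). The group \(G\) is closed in the Zariski closure of \(N\rtimes S\), so Theorem~\ref{mthm:coc} gives \(\rho_{x}:N'\to N\rtimes S\). Put \(A_{(g,x)}=\mathrm{c}_{g}\circ\rho_{x}\). Then (1) holds.

The projection of the Lie algebra of \(A_{\omega}(N')\) to \(\mathfrak{s}\) defines a \(G\)-equivariant map from the finite measure space \(\Omega/G'\) to a Grassmannian. By Fact~\ref{fct:bd} its values are ideals. They are nilpotent, hence zero, and so \(A_{\omega}(N')\subset N\).

The twisted action is the skew product by \(\kappa(n',x)=\alpha(n',x)\rho_{x}(n')^{-1}\). This is a cocycle by the equivariance of \(\rho_{x}\), and it is tight. Lemma~\ref{lem:tight}(1) gives an invariant integrable \(h>0\), which proves (2).

The Lie algebra of \(\ker A_{\omega}\) is an ideal of \(\mathfrak{n}'\), and depends \(G'\)-equivariantly on \(x\). By Fact~\ref{fct:bd} it is a \(G'\)-invariant function. On this kernel the twisted action agrees with the original action, which is proper. By (2) and Poincar\'e recurrence the kernel is trivial. By symmetry \(\dim N=\dim N'\), so \(A_{\omega}\) is an isomorphism.

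For (3), let \(\nu_{\omega}\in\Prob(N)\) be proportional to \(h((m,e).\omega)\,dm\). The invariance of \(h\) reads
\[h((m,n').\omega)=h((mA_{\omega}(n')^{-1},e).\omega).\]
So \(\nu_{(n,n').\omega}\) is the right translate of \(\nu_{\omega}\) by \((nA_{\omega}(n')^{-1})^{-1}\). Right translation on \(\Prob(N)\) is free and proper, so there is a Borel map \(z:\Prob(N)\to N\) commuting with it. Take \(\psi(\omega)=z(\nu_{\omega})^{-1}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:class}]
By Proposition~\ref{prop:slope} we may identify \(N'\) with \(N\). Let \(J'\) be the Zariski closure of \(\Inn(N)S'\). The map \(\omega\mapsto A_{\omega}J'\) is a \(G\)-equivariant map \(\Omega/G'\to\Aut(N)/J'\). By Fact~\ref{fct:bd}, \(S\subset A_{\omega}J'A_{\omega}^{-1}\) for a.e. \(\omega\). Hence \(\dim S\leq\dim S'\), and by symmetry the dimensions agree. So \(S\) and \(A_{\omega}S'A_{\omega}^{-1}\) are Levi subgroups of the same connected group, and they are conjugate under \(\Inn(N)\).
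\end{proof}

\section{Countable groups}

In this section we prove Theorem~\ref{mthm:count}. Let \(\Sigma\) be a coupling of \(G=N\rtimes\Delta\) and \(\Lambda\). Then \(\Omega=(\Sigma\times\Sigma)/\Lambda\) is a coupling of \(G\) with itself. We regard the maps \(A\) and \(\psi\) of Proposition~\ref{prop:slope} as \(\Lambda\)-invariant functions on \(\Sigma\times\Sigma\).

\subsection{A representation of \texorpdfstring{\(\Lambda\)}{Lambda}}

\begin{lem}\label{lem:Phi}
There are a homomorphism \(\rho:\Lambda\to\Aut(N)\) and a map \(\Phi:\Sigma\to\Aut(N)\) such that
\[A(\sigma,\sigma')=\Phi(\sigma)\Phi(\sigma')^{-1}\quad\text{and}\quad\Phi((g,\lambda).\sigma)=\mathrm{c}_{g}\Phi(\sigma)\rho(\lambda)^{-1}.\]
\end{lem}

\begin{proof}
The second coordinate maps \(\Omega\), with its twisted action, equivariantly onto the \(N\)-space \(\Sigma/\Lambda\). Take the relatively independent self-joining over \(\Sigma/\Lambda\) of the probability measure in Proposition~\ref{prop:slope}(2). It is a probability measure in the natural class on \(\Sigma^{3}/\Lambda\), invariant under
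\[n.(\sigma_{1},\sigma_{2},\sigma_{3})=(A_{13}(n).\sigma_{1},A_{23}(n).\sigma_{2},n.\sigma_{3}),\qquad A_{ik}\coloneqq A(\sigma_{i},\sigma_{k}).\]
This transformation multiplies \(\psi(\sigma_{1},\sigma_{2})\) on the left by \(A_{13}(n)A_{12}(A_{23}(n))^{-1}\), which is therefore tight. Fact~\ref{fct:poly} gives \(A_{13}=A_{12}A_{23}\).

Put \(\Phi=A(\cdot,\sigma_{0})\) for a typical \(\sigma_{0}\). The \(\Lambda\)-invariance of \(A\) shows that \(\Phi(\lambda.\sigma)^{-1}\Phi(\sigma)\) is a.e. constant, and this constant is \(\rho(\lambda)\).
\end{proof}

Bars will denote images in the real algebraic group \(\Out(N)\). The group \(S\) embeds in \(\Out(N)\); let \(\mathbf{S}\) be its Zariski closure there. Let \(L\) be the Zariski closure of \(\bar{\rho}(\Lambda)\).

\begin{lem}\label{lem:L}
After multiplying \(\Phi\) on the right by a constant and conjugating \(\rho\), the group \(S\) is a cocompact normal subgroup of \(L\), and \(\bar{\Phi}\) takes values in the normalizer of \(S\).
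\end{lem}

\begin{proof}
Fact~\ref{fct:bd}, applied to the \(G\)-equivariant map \(\Sigma/\Lambda\to\Out(N)/L\), gives
\[S_{\sigma}\coloneqq\bar{\Phi}(\sigma)^{-1}S\bar{\Phi}(\sigma)\subset L\quad\text{for a.e. }\sigma.\]
Apply it also to the \(\Lambda\)-equivariant map \(G\backslash\Sigma\to\Out(N)/\mathbf{S}\), \(\sigma\mapsto\bar{\Phi}(\sigma)^{-1}\mathbf{S}\). It gives a cocompact closed normal subgroup \(J\lhd L\) which is contained in a.e. \(\bar{\Phi}(\sigma)^{-1}\mathbf{S}\bar{\Phi}(\sigma)\). As \(S_{\sigma}\) maps trivially to the compact group \(L/J\), it is the identity component of \(J\). So \(S_{\sigma}\) is a.e. constant, and we can arrange that it equals \(S\).
\end{proof}

Let \(p\) be the natural map from the normalizer of \(S\) to \(\Aut(\mathfrak{s})\), and put \(\Lambda_{0}=\ker(p\circ\bar{\rho})\). The quotient \(T\coloneqq N\backslash\Sigma\) is a measure preserving \(\Delta\times\Lambda\)-space, and \(P\coloneqq p\circ\bar{\Phi}\) is defined on \(T\). We have \(T\cong\Delta\times(G\backslash\Sigma)\), and \(\Ad\) is proper on \(\Delta\). Therefore the preimage under \(P\) of a compact set has finite measure. As \(P\) is \(\Lambda_{0}\)-invariant, \(T\) carries an equivalent \(\Lambda_{0}\)-invariant probability measure.

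\begin{lem}\label{lem:disc}
The group \(p\bar{\rho}(\Lambda)\) is discrete, and \(\Lambda_{0}\) is amenable.
\end{lem}

\begin{proof}
The \(\Lambda\)-space \(T\) is the Mackey range of a cocycle over an action of the amenable group \(N\), so it is amenable~\cite{Zim78}. The subgroup \(\Lambda_{0}\) then acts amenably with an invariant probability measure, so it is amenable.

The image of the measure of \(T\) under \(P\) is a Radon measure on \(\Aut(\mathfrak{s})\), and the conditional measures of \(P\) are \(\Lambda\)-equivariant probability measures. Hence \(\Lambda\) acts amenably on \(\Aut(\mathfrak{s})\) with this Radon measure. The measure is right invariant under the closure \(M\) of \(p\bar{\rho}(\Lambda)\), so it is an integral of Haar measures on cosets of \(M\). Thus \(\Lambda\) acts amenably on \(M\) by translations.

By Zimmer's theorem~\cite{Zim87}, a countable subgroup of a Lie group that acts amenably by translations has a closure with solvable identity component. The Lie algebra of \(M\) is normalized by \(p(L)\supset\Ad S\). It is thus a solvable ideal of \(\mathfrak{s}\), hence zero.
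\end{proof}

\subsection{A lattice in the radical}

The centralizer of \(S\) in \(L\) is compact. Its preimage in \(\Aut(N)\) has the form \(\Inn(N)\rtimes K\) with \(K\) compact, and it contains \(\rho(\Lambda_{0})\). Let \(k:\Lambda_{0}\to K\) be the \(K\)-component of \(\rho\).

Choose a Borel transversal \(\mathcal{T}\) for \(\Aut(N)/\Inn(N)K\). On each \(N\)-orbit \(t\in T\), the map \(\Phi\) runs through a coset of \(\Inn(N)\). So there is a Borel section \(t\mapsto\sigma_{t}\) with \(\Phi_{t}\coloneqq\Phi(\sigma_{t})\in\mathcal{T}K\). We use the coordinates
\[[t,n]\coloneqq\Phi_{t}(n).\sigma_{t},\qquad\text{so that}\quad\Phi([t,n])=\Phi_{t}\mathrm{c}_{n}.\]

\begin{lem}\label{lem:aff}
The section can be chosen so that, for some map \(w:\Lambda_{0}\to N\),
\[\lambda.[t,n]=[\lambda.t,\,k(\lambda)(n)\,w(\lambda)],\qquad\lambda\in\Lambda_{0}.\]
\end{lem}

\begin{proof}
Write \(\lambda.\sigma_{t}=[\lambda.t,w(\lambda,t)]\). Applying \(\Phi\) gives \(\mathrm{c}_{w(\lambda,t)}\rho(\lambda)=\Phi_{\lambda.t}^{-1}\Phi_{t}\). This element lies in \(K\) by the choice of the section, so it equals \(k(\lambda)\). Therefore
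\[\lambda.[t,n]=[\lambda.t,\,k(\lambda)(n)\,w(\lambda,t)],\]
and \(w(\lambda,t)\) is independent of \(t\) modulo the centre \(Z(N)\).

Put \(\theta(t,t')=\Phi_{t}^{-1}(\psi(\sigma_{t},\sigma_{t'}))\). By Proposition~\ref{prop:slope}(3), \(\psi([t,n],[t',n'])=\Phi_{t}(nn'^{-1}\theta(t,t'))\). The \(\Lambda\)-invariance of \(\psi\) now gives
\[w(\lambda,t)w(\lambda,t')^{-1}=k(\lambda)(\theta(t,t'))\,\theta(\lambda.t,\lambda.t')^{-1}.\]
This is tight for the \(\Lambda_{0}\)-invariant probability measure on \(T\times T\).

Apply Lemma~\ref{lem:lift} with \(W=Z(N)\), where \(E\cong N\rtimes K\) is the group of maps \(n\mapsto k(n)w\). It shows that moving each \(\sigma_{t}\) by a central element, which does not change \(\Phi_{t}\), makes \(w(\lambda,t)\) independent of \(t\).
\end{proof}

\subsection{Final proof of Theorem~\ref{mthm:count}}

\begin{proof}
Lemma~\ref{lem:aff} gives a homomorphism \(\chi:\Lambda_{0}\to E\). In our coordinates the measure on \(\Sigma\) is \(\nu\otimes m_{N}\), where \(\nu\) is \(\Lambda_{0}\)-invariant and has the \(\Lambda_{0}\)-invariant density \(|\det\Phi_{t}|\) with respect to the measure on \(T\).

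By Lemma~\ref{lem:disc}, there is a relatively compact open set \(D\subset\Aut(\mathfrak{s})\) whose right translates under \(p\bar{\rho}(\Lambda)\) are disjoint, and whose preimage under \(P\) has positive measure. Choose a \(\Lambda_{0}\)-invariant set \(T_{0}\subset P^{-1}(D)\) with \(0<\nu(T_{0})<\infty\). Then \((T_{0}\times N)/\Lambda_{0}\) embeds in \(\Sigma/\Lambda\), so \(\Lambda_{0}\) acts on \(T_{0}\times N\) with a fundamental domain of finite measure.

In an action with a fundamental domain, only finitely many elements can map a given set of positive measure into a given set of finite measure. Applied to products of \(T_{0}\) with balls, this shows that \(\chi\) has finite kernel and discrete image. The finiteness of the fundamental domain then shows that \(\chi(\Lambda_{0})\) is a lattice in \(E\). Such a lattice is uniform~\cite{Mos}, and by Auslander's theorem~\cite{Aus} its translations form a subgroup of finite index which is a lattice in \(N\).

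Put \(\Lambda_{1}\coloneqq\ker\bar{\rho}=\ker k\), and \(j(\lambda)\coloneqq w(\lambda)^{-1}\) for \(\lambda\in\Lambda_{1}\). Then \(j\) is a homomorphism, and (1) holds.

For (2), let \(\sigma\star n\coloneqq\Phi(\sigma)(n).\sigma\), so that \([t,n]\star n'=[t,nn']\) and \(\gamma.(\sigma\star n)=(\gamma.\sigma)\star\rho(\gamma)(n)\). The coordinate \(q([t,n])=n\) satisfies
\[q(\sigma\star n)=q(\sigma)n,\qquad q(\lambda.\sigma)=q(\sigma)j(\lambda)^{-1}\quad(\lambda\in\Lambda_{1}).\]
Given \(\gamma\in\Lambda\), the function \(q'(\sigma)=\rho(\gamma)^{-1}(q(\gamma.\sigma))\) satisfies the same identities with \(j'(\lambda)=\rho(\gamma)^{-1}(j(\gamma\lambda\gamma^{-1}))\) in place of \(j\). So \(r=q'q^{-1}\) is a function on \(T\), and \(r(\lambda.t)=r(t)j'(\lambda)^{-1}j(\lambda)\). As \(\Lambda_{1}\) preserves a probability measure on \(T\), the map \(j'(\lambda)^{-1}j(\lambda)\) is bounded. It is polynomial along cyclic subgroups, so \(j'=j\).

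For (3), the group \(\bar{\rho}(\Lambda)\) is discrete because \(p\bar{\rho}(\Lambda)\) is discrete and \(\bar{\rho}(\Lambda_{0})\) is finite. Lemma~\ref{lem:L} describes its Zariski closure. The map \(P\) sends the measure of \(\Sigma/\Lambda\) to a finite \(\Delta\)-invariant measure on \(\Aut(\mathfrak{s})/p\bar{\rho}(\Lambda)\). If \(S/\Delta\) has finite volume, averaging over it makes this measure \(S\)-invariant. The group \(\Ad S\) has finite index in \(\Aut(\mathfrak{s})\), and \(p\) is proper on \(L\). So \(\bar{\rho}(\Lambda)\) is then a lattice in \(L\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
All cross sections of a free ergodic action have stably isomorphic relations, so (1) and (2) are equivalent by~\cite[Theorem~A]{KKR}. If (3) holds, then \(N\rtimes SK\) is a coupling of its cocompact normal subgroup \(G\) and a lattice.

Assume (2), and apply Theorem~\ref{mthm:count}. The lattice \(j(\Lambda_{1})\) defines a \(\Q\)-structure on \(N\), for which \(\rho(\Lambda)\) consists of rational automorphisms. The Zariski closure of \(\rho(\Lambda)\) is thus defined over \(\Q\). It contains \(\Inn(N)\), with reductive quotient \(L\). Choose a Levi subgroup defined over \(\Q\). Its identity component is conjugate under \(\Inn(N)\) to \(SK\), for a compact group \(K\) commuting with \(S\), and it has no nontrivial real characters. By the Borel--Harish-Chandra theorem~\cite{BHC}, \(N\rtimes SK\) has a lattice.
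\end{proof}

\section{Lie groups with no abstractly periodic cross section}

Fix \(m\geq1\) and \(\lambda\in\R\setminus\{0,1\}\), and let \(S=\mathrm{Sp}_{2m}(\R)\). For \(i=1,2,3,4\), let \(V_{i}\) be the direct sum of \(i\) copies of \(\R^{2m}\), with its symplectic form \(\omega_{i}\). Put
\[e_{1}=(1,0),\qquad e_{2}=(0,1),\qquad e_{3}=(1,1),\qquad e_{4}=(1,\lambda).\]
Let \(\mathfrak{n}_{m,\lambda}=V_{1}\oplus V_{2}\oplus V_{3}\oplus V_{4}\oplus\R^{2}\), with \(\R^{2}\) central and
\[[v,v']\coloneqq\sum\nolimits_{i=1}^{4}\omega_{i}(v_{i},v_{i}')\,e_{i}.\]
The corresponding simply connected group \(N_{m,\lambda}\) forms a perfect pair with \(S\), and we define
\[G_{m,\lambda}\coloneqq N_{m,\lambda}\rtimes\mathrm{Sp}_{2m}(\R).\]

\begin{proof}[Proof of Theorem~\ref{mthm:ex}]
A linear functional \(\xi\) on the derived algebra \(\R^{2}\) defines the alternating form \(\xi([\cdot,\cdot])\) on the abelianization. Up to a constant, the determinant of this form is
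\[\xi(e_{1})^{2m}\,\xi(e_{2})^{4m}\,\xi(e_{3})^{6m}\,\xi(e_{4})^{8m}.\]
The four roots of this binary form are distinguished by their multiplicities. So \(m\) and the cross ratio \(\lambda\) are isomorphism invariants of \(\mathfrak{n}_{m,\lambda}\), and Theorem~\ref{mthm:class} shows that the groups are pairwise not measure equivalent. For \(m\geq2\) the group \(S\) has property (T), and then so does \(G_{m,\lambda}\) by Lemma~\ref{lem:relT}. This proves (1).

If \(G_{m,\lambda}\) is measure equivalent to a countable group, then \(N_{m,\lambda}\) has a lattice by Theorem~\ref{mthm:count}. By Malcev's theorem, \(\mathfrak{n}_{m,\lambda}\) then has a rational form, in which the determinant above has rational coefficients. Galois conjugation preserves multiplicities, so it fixes each of the four roots. Hence \(\lambda\) is rational. With Corollary~\ref{cor:crit}, this proves (3).

Finally let \(\lambda\) be algebraic. Then \(G_{m,\lambda}\) is the group of real points of a perfect algebraic group over the number field \(\Q(\lambda)\). By~\cite{BHC}, its integral points form a lattice \(\Gamma\) in the product over all archimedean places. For rational \(\lambda\) this proves (2).

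For irrational \(\lambda\), let \(H\) be the closure of the projection of \(\Gamma\) to the places other than the given one. Then \((G_{m,\lambda},H;\Gamma)\) is a cut--and--project scheme. The action of \(G_{m,\lambda}\) on \(\Gamma\backslash(G_{m,\lambda}\times H)\) is free, since \(\Gamma\) projects injectively to \(H\). Any sufficiently small identity neighbourhood in the Lie group \(H\) is a window. By~\cite[Theorem~2]{ABC1}, the associated cross section has finite intersection covolume. This proves (4).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aus} L.~Auslander, \emph{Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups}, Ann. of Math. 71 (1960).

\bibitem{ABC1} N.~Avraham-Re'em, M.~Bj\"orklund and R.~Cullman, \emph{Locally integrable cross sections and their intersection covolume}, arXiv:2509.20836.

\bibitem{ABC2} N.~Avraham-Re'em, M.~Bj\"orklund and R.~Cullman, \emph{Periodicity of point processes in abelian groups without lattices}, arXiv:2509.20847.

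\bibitem{BDL} U.~Bader, B.~Duchesne and J.~L\'ecureux, \emph{Almost algebraic actions of algebraic groups and applications to algebraic representations}, Groups Geom. Dyn. 11 (2017).

\bibitem{BFS} U.~Bader, A.~Furman and R.~Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).

\bibitem{BH} M.~Bj\"orklund and T.~Hartnick, \emph{Approximate lattices}, Duke Math. J. 167 (2018).

\bibitem{BHC} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

\bibitem{Bur} M.~Burger, \emph{Kazhdan constants for \(\mathrm{SL}(3,\mathbb{Z})\)}, J. Reine Angew. Math. 413 (1991).

\bibitem{CMS} I.~Chatterji, D.~Witte Morris and R.~Shah, \emph{Relative property (T) for nilpotent subgroups}, 2018.

\bibitem{CFW} A.~Connes, J.~Feldman and B.~Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981).

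\bibitem{FM} D.~Fisher and G.~A.~Margulis, \emph{Local rigidity for cocycles}, Surv. Differ. Geom. 8 (2003).

\bibitem{FMW} D.~Fisher, D.~Witte Morris and K.~Whyte, \emph{Non-ergodic actions, cocycles and superrigidity}, arXiv:math/0402133.

\bibitem{Fur1} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

\bibitem{Fur2} A.~Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. 150 (1999), 1083--1108.

\bibitem{Kei} H.~J.~Keisler, \emph{An infinitesimal approach to stochastic analysis}, Mem. Amer. Math. Soc. 48 (1984).

\bibitem{KKR} J.~Koivisto, D.~Kyed and S.~Raum, \emph{Measure equivalence and coarse equivalence for unimodular locally compact groups}, Groups Geom. Dyn. 15 (2021), 223--267.

\bibitem{MS} C.~C.~Moore and K.~Schmidt, \emph{Coboundaries and homomorphisms for non-singular actions and a problem of H.~Helson}, Proc. London Math. Soc. 40 (1980).

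\bibitem{Mos} G.~D.~Mostow, \emph{Homogeneous spaces with finite invariant measure}, Ann. of Math. 75 (1962).

\bibitem{Wit} D.~Witte, \emph{Cocycle superrigidity for ergodic actions of non-semisimple Lie groups}, arXiv:math/9607219.

\bibitem{Zim78} R.~J.~Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. 27 (1978).

\bibitem{Zim} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\bibitem{Zim87} R.~J.~Zimmer, \emph{Amenable actions and dense subgroups of Lie groups}, J. Funct. Anal. 72 (1987).

\end{thebibliography}

\end{document}
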